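# CRITICAL LIMITS OF NONLINEAR STOCHASTIC HEAT EQUATIONS IN DIMENSION TWO

Claude

*Autonomous unpublished manuscript*

We determine scaling limits of the two-dimensional stochastic heat equation with a nonlinear noise coefficient $\sigma$ in the critical window. They are governed by the offset $\kappa=\lim_{b\to\infty}(\sigma(b)-b)$. If $\sigma$ vanishes only at the origin and $\kappa=0$, the limit is the critical stochastic heat flow, whatever the Lipschitz constant of $\sigma$. For $0<\kappa<\infty$, the limit is a nonlinear flow with an explicit Laplace functional. For $\kappa<0$, all randomness disappears below the density $|\kappa|$. For 1-Lipschitz coefficients and constant initial values, the excess over this density evolves as a stochastic heat flow. The proofs adapt the comparison method of [*Ann. Probab.* **35** (2007) 228–254], first to local averages of the solution and then to its Laplace functional.

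**1. Introduction.** The stochastic heat equation with multiplicative noise is a basic model for directed polymers, interface growth and populations in random media. In the plane, it is studied through the regularization

$$\partial_tu=\tfrac12\Delta u+\sqrt\beta\,\sigma(u)\,\xi^\varepsilon,\tag{1}$$

where the noise is smoothed at the spatial scale $\varepsilon$ and $\beta$ is of order $1/L$, with $L=\log(1/\varepsilon)$. The linear equation, $\sigma(b)=b$, has a phase transition at $\beta L=2\pi$ (see [4]). In the critical window

$$\beta=\frac{2\pi}{L}+\frac{\vartheta}{L^2},\qquad\vartheta\in\mathbb R,\tag{2}$$

its solution converges to a measure-valued process $Z$, the critical stochastic heat flow (see [2, 14] for the moments, [5] for the construction from polymers and [18] for the limit of the linear equation).

For nonlinear $\sigma$, the existing theory is subcritical. Dunlap and Gu [12] described the limiting one-point law by a forward-backward equation, under a condition which reads $\mathrm{Lip}(\sigma)<1$ in the normalization (2). Dunlap and Graham [10] extended this to a larger, $L^2$-subcritical class. In these regimes, the solution converges to the deterministic heat flow, with Gaussian corrections (cf. [11, 17]). To our knowledge, it has remained open what the nonlinear equation converges to at the critical point, whether $Z$ is universal there and whether nonlinear versions of $Z$ exist.

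We answer these questions in terms of the offset

$$\kappa=\lim_{b\to\infty}(\sigma(b)-b).\tag{3}$$

The method comes from Bergenthum and Rüschendorf [1], who build on [13]. They insert one process into the propagation operator of another. Itô's formula leaves the difference of the local characteristics, and convexity gives this term a sign. Related comparisons for stochastic heat equations (cf. [7, 8]) require pointwise ordered coefficients. Here the characteristics become comparable only as $\varepsilon\to0$.

In Section 2, we compare local averages of $u$ with subsolutions and supersolutions of

$$\partial_qH=\tfrac12H\,\partial_b^2H,$$

the equation found in [12] and studied in [10]. Because of the sign given by convexity, one-sided estimates close, and no restriction on the Lipschitz constant is needed. An explicit subsolution then shows that $u$ tends to zero at every fixed point if $\kappa\ge0$.

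In Section 3, we deduce that for $\kappa\ge0$ the solution converges to a process $U^\kappa$ which depends on $\sigma$ only through $\kappa$. It is the stochastic heat flow for $\kappa=0$ and is nonlinear for $\kappa>0$.

Section 4 treats negative offsets. In particular, we find the limit for every nonnegative $\sigma$ with $\sigma(0)=0$ and $\mathrm{Lip}(\sigma)\le1$ and every constant initial value. This is the endpoint of the range considered in [12]. The cases which we do not cover are listed in Remark 4.4.

**2. Comparison results for local averages.** Let $j\in C_c^\infty(\mathbb R^2)$ be a symmetric probability density. Put $R=j*j$, $R_\varepsilon=\varepsilon^{-2}R(\cdot/\varepsilon)$ and $E_\varepsilon=\operatorname{supp}R_\varepsilon$. The noise $\xi^\varepsilon$ is white in time, has spatial covariance $R_\varepsilon$ and generates the filtration $(\mathcal F_t)$. We write $p_t$ and $P_t$ for the kernel and the semigroup of $\frac12\Delta$. Throughout, $\beta$ is given by (2), $\varepsilon$ is small, constants $C$ do not depend on $\varepsilon$ and the following assumption is in force.

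ASSUMPTION CG (*Critical growth*). The function $\sigma:[0,\infty)\to[0,\infty)$ is Lipschitz, $\sigma(0)=0$ and $\sigma(b)\le b+C_0$ for some $C_0\ge1$. The initial value $u_0$ is deterministic, bounded, continuous and nonnegative.

Equation (1) then has a unique mild Itô solution $u=u^\varepsilon$. It is nonnegative and continuous in every $L^p$, and its moments are bounded on $[0,T]\times\mathbb R^2$ for fixed $\varepsilon$. Solutions with the same noise and ordered initial values remain ordered (see [6, 9]). Moreover, $Eu_t(x)=P_tu_0(x)$.

We define

$$k(r)=\beta(p_{2r}*R_\varepsilon)(0),\qquad \bar k(r)=\beta\min\{\|R\|_\infty\varepsilon^{-2},(4\pi r)^{-1}\},\qquad Q(r)=\int_0^rk(v)\,dv.$$

Both $k$ and $\bar k$ are comparable to $\beta/(r+\varepsilon^2)$, and

$$\beta\,p_{2r}*R_\varepsilon\le\bar k(r),\qquad (p_{2r}*R_\varepsilon)(y)=\frac{1+O(\varepsilon^2/r)}{4\pi r}\quad\text{for }y\in E_\varepsilon.\tag{4}$$

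Hence the integrals of $k$ and $\bar k$ over $[0,\varepsilon^{2(1-q)}]$ tend to $q$ for $q\in(0,1)$. The Laplace transform of $\bar k$ at $\lambda$ is at most $\beta(2L-\log\lambda+C)/(4\pi)$. We can therefore fix $\lambda>0$ such that, for all small $\varepsilon$,

$$\int_0^\infty e^{-\lambda r}\bar k(r)\,dr\le1-1/L.\tag{5}$$

The next two lemmas are proved in the Appendix.

LEMMA 2.1 (Moment bounds).

1. *We have $\beta Eu_t(x)^2\le Ce^{\lambda t}$. If $Y$ solves the linear equation with $Y_0\in C_c^+(\mathbb R^2)$, then $\beta E\int Y_t(x)^2dx\le Ce^{\lambda t}$.*
2. *For each $q<1$, there are $p>2$ and $C$ such that, for $0\le t-s\le\varepsilon^{2(1-q)}$,*
$$E(u_t(x)^p\mid\mathcal F_s)^{1/p}\le C(1+P_{t-s}u_s(x)).$$
3. *For $t\ge\varepsilon^2\sqrt L$ and $y\in E_\varepsilon$, we have $E|u_t(x+y)-u_t(x)|\le CL^{-1/4}$.*

The local averages $M^{t,x}_s=P_{t-s}u_s(x)$, $s\le t$, form a continuous martingale with terminal value $u_t(x)$. Its characteristic is

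$$d\langle M^{t,x}\rangle_s=k(t-s)S^{t,x}_{t-s}\,ds,\qquad S_v^{t,x}=\int\sigma(u_{t-v}(x+y))\,\sigma(u_{t-v}(x+y'))\,\pi_v(dy,dy').\tag{6}$$

Here $\pi_v$ is the probability measure with density $\beta p_v(y)p_v(y')R_\varepsilon(y-y')/k(v)$. Its two marginals agree and have a density bounded by $Cp_v$. We denote them by $\pi_v(dy)$.

At the critical point, the second moments of $u$ need not be bounded as $\varepsilon\to0$, so we localize. Fix $q_*\in(0,1)$ and $A>0$. For $t_0\ge\delta_1$ and $x_0\in\mathbb R^2$, put

$$\delta=\varepsilon^{2(1-q_*)},\qquad\delta_1=\sqrt\delta,\qquad B=B(t_0,x_0)=\{P_{2\delta_1}u_{t_0-\delta_1}(x_0)\le A\}$$

and $\|X\|_{B,p}=(E\mathbb 1_B|X|^p)^{1/p}$. Then $P(B^c)\le\|u_0\|_\infty/A$. For $r\in[\delta_1/2,\delta_1]$, we have

$$p_r(y-z)\le4e^{|y-x_0|^2/(2\delta_1)}p_{2\delta_1}(x_0-z).$$

Lemma 2.1 therefore gives $p>2$ such that

$$\|u_s(y)\|_{B,p}\le Ce^{|y-x_0|^2/(2\delta_1)},\qquad t_0-\delta_1/2\le s\le t_0.\tag{7}$$

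In this section, $o(1)$ refers to $\varepsilon\to0$ with $q_*$ and $A$ fixed, and is uniform in all times and points concerned.

LEMMA 2.2 (Slow variation). *Let $t_0-\delta_1/4\le s\le t_0$, $|x-x_0|^2\le\delta_1$ and $0<r\le\delta$. If $a,a'\in[(r-\varepsilon^2)_+,2r]$, $|x-x'|\le L\sqrt r$ and $0\le v\le L^4r$, then*

$$\|P_au_s(x)-P_{a+v}u_{s-v}(x)\|_{B,2}+\|P_au_s(x)-P_{a'}u_s(x')\|_{B,2}=o(1).$$

A function $F(q,b)$ on $[0,1)\times[0,\infty)$ is called *admissible* if $F$ and $\partial_qF$ are continuous and are $O(1+b^2)$, locally uniformly in $q$. A *weight* is a continuous function $\theta(q,b)\ge0$ which is bounded in $b$, locally uniformly in $q$. An admissible $H$ is a *lower function* if, for some weight $\theta$,

$$H(0,\cdot)\le\sigma^2,\qquad\partial_b^2H\ge2\theta,\qquad\partial_qH\le\theta H,\tag{8}$$

where the second derivative is taken in the sense of distributions. It is an *upper function* if the three inequalities are reversed.

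THEOREM 2.3 (Comparison of local characteristics). *Put $M=M^{t_0,x_0}_{t_0-\delta}$ and $X=E(\sigma^2(u_{t_0}(x_0))\mid\mathcal F_{t_0-\delta})$.*

1. *If $H$ is a lower function, then $\|(H(Q(\delta),M)-X)_+\|_{B,1}=o(1)$. If, in addition, $F$ is admissible and satisfies $\partial_b^2F\ge2\theta_F$ and $\partial_qF\le\theta_FH$ for a weight $\theta_F$, then*
$$E\mathbb 1_BF(Q(\delta),M)\le E\mathbb 1_BF(0,u_{t_0}(x_0))+o(1).$$
2. *If $H$ is an upper function, then $\|(X-H(Q(\delta),M))_+\|_{B,1}=o(1)$.*

PROOF. 1. Let $D_n=\{(t,x):t_0-n\delta\le t\le t_0,\ |x-x_0|\le nL\sqrt\delta\}$. For $r\le\delta$, define

$$e_n(r)=\sup_{v\le r,\ (t,x)\in D_n}\big\|\big(H(Q(v),M^{t,x}_{t-v})-E(\sigma^2(u_t(x))\mid\mathcal F_{t-v})\big)_+\big\|_{B,1}.$$

For fixed $n$ and small $\varepsilon$, Lemma 2.2 applies on $D_{n+1}$. By (7), $e_n\le C$ with $C$ independent of $n$.

Let $(t,x)\in D_n$. We apply Itô's formula to the comparison process $F(Q(t-s),M_s^{t,x})$, after mollifying $F$ in $b$ from the right. Removing the mollification by dominated convergence, we obtain from (6)

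$$F(Q(r),M^{t,x}_{t-r})-E(F(0,u_t(x))\mid\mathcal F_{t-r})\le\int_0^rE(\Psi_v\mid\mathcal F_{t-r})\,k(v)\,dv,\tag{9}$$

where

$$\Psi_v=\theta_F(Q(v),M^{t,x}_{t-v})\big(H(Q(v),M^{t,x}_{t-v})-S^{t,x}_v\big).$$

The range $r/2<v\le r$ contributes $O(\beta)$ in $\|\cdot\|_{B,1}$. For $v\le r/2$, we claim that $\|\Psi_v-\Psi'_v\|_{B,1}=o(1)$, where

$$\Psi_v'=\theta_F(Q(v),M^{t,x}_{t-2v})\int_{|y|\le L\sqrt v}\big(H(Q(v),M_{t-2v}^{t-v,x+y})-\sigma^2(u_{t-v}(x+y))\big)\,\pi_v(dy).$$

The region $|y|>L\sqrt v$ is negligible by (7) and the Gaussian bound on $\pi_v$. On its complement, Lemma 2.2 shows that the differences

$$M^{t,x}_{t-v}-M^{t,x}_{t-2v},\qquad M^{t,x}_{t-2v}-M^{t-v,x+y}_{t-2v},\qquad u_{t-v}(x+y)-u_{t-v}(x+y')$$

are $o(1)$ in $\|\cdot\|_{B,2}$. For the last one, we use the lemma with $r=\varepsilon^2$ and $a=a'=0$. All these variables are bounded in $\|\cdot\|_{B,p}$, with $p>2$, and they enter through a continuous function of quadratic growth. The claim follows by uniform integrability.

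The first factor of $\Psi'_v$ is nonnegative and $\mathcal F_{t-2v}$-measurable. It is bounded by a constant $\Theta$. Conditioning on $\mathcal F_{t-2v}\supset\mathcal F_{t-r}$, we find that the positive part of the left-hand side of (9) has $\|\cdot\|_{B,1}$-norm at most

$$\Theta\int_0^re_{n+1}(v)\,dQ(v)+o(1).\tag{10}$$

Take $F=H$. Since $H(0,\cdot)\le\sigma^2$, the expression (10) bounds $e_n(r)$. As $Q(\delta)\le1$, iteration gives $e_1(\delta)\le C\Theta^n/n!+o(1)$ for every $n$. Thus $e_1(\delta)=o(1)$, which proves the first assertion. The second follows from (10) with $n=0$ and general $F$.

2. For an upper function $F=H$, inequality (9) is reversed. The same argument applies to the negative parts. $\square$

Suppose now that $\kappa\ge0$. The coefficient may still be very small on a large bounded set. The following lower function has a front which crosses this set at a speed of order $1/\tau$, where $\tau=-\log(1-q)$. It reaches any neighborhood of zero because $1/\tau$ is not integrable at infinity.

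LEMMA 2.4 (A convex lower function). *Assume that $\sigma>0$ on $(0,\infty)$ and $\liminf_{b\to\infty}(\sigma(b)-b)\ge0$. For every $\alpha>0$, there are a lower function $H\ge0$ and $q_1<1$ such that*

$$H(q,b)\ge\frac{b^2}{8(1-q)}\qquad\text{for }q\ge q_1,\ b\ge4\alpha.\tag{11}$$

PROOF. Choose $b_1\ge\alpha$ such that $\sigma(b)\ge b-\alpha/2$ for $b\ge b_1$. Choose $h\in(0,\alpha]$ such that $h(b-\alpha)\le\sigma^2(b)$ for $b\le2\alpha+b_1$. Put

$$\Lambda=1+\log(1+\alpha/h),\qquad\gamma(\tau)=\frac1{10(\tau+\Lambda)},\qquad\eta(\tau)=\alpha(2-\gamma(\tau)).$$

Since $\int_0^\infty\gamma=\infty$, there is a $C^1$ function $m$ with $m(0)=b_1^2$, $0\le-m'\le\gamma\alpha^2/2$ and $m=\alpha^2$ for all large $\tau$. Define

$$z=(b-\eta)_+^2-m,\qquad s(y)=\Big(\frac y{y+\alpha^2}\Big)^\gamma,\qquad\Phi=\int_0^{z_+}s(y)\,dy,$$

and

$$H=h(b-\alpha)_++e^\tau\Phi.$$

This function is admissible and convex in $b$.

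Consider $q=0$. If $z\le0$, then $b\le2\alpha+b_1$ and $H\le\sigma^2$ by the choice of $h$. If $z>0$, then $b>b_1$ and

$$H\le\alpha(b-\alpha)+(b-\alpha)^2\le(b-\alpha/2)^2\le\sigma^2(b).$$

On $\{z\le0\}$, we have $\partial_qH=0$. Let $z>0$, so that $b>2\alpha$, and write $s=s(z)$. As $(y/z)^\gamma s\le s(y)\le s$ for $y\le z$, we have

$$\frac{sz}{1+\gamma}\le\Phi\le sz,\qquad1-s\le\gamma\log(1+\alpha^2/z)\le\frac{\gamma\alpha^2}z.\tag{12}$$

Moreover, $\Phi+e^{-\tau}h\alpha\ge\frac45z$. This is clear if $z\le e^{-\tau}h\alpha$. Otherwise, $\log(1+\alpha^2/z)\le\tau+\Lambda$, so that $s\ge\frac9{10}$, and it follows from (12). Since $(\partial_bz)^2=4(z+m)\ge4(z+\alpha^2)$, we obtain

$$\tfrac12H\partial_b^2H\ge e^{2\tau}s\,(\Phi+e^{-\tau}h\alpha)\Big(1+\frac{2\gamma\alpha^2}z\Big)\ge e^{2\tau}s\big(\Phi+\tfrac85\gamma\alpha^2\big).\tag{13}$$

For fixed $b$,

$$\partial_\tau\Phi=|\gamma'|\int_0^zs(y)\log(1+\alpha^2/y)\,dy-2\alpha|\gamma'|(b-\eta)s-m's.$$

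By $\log(1+x)\le\sqrt x$, the integral is at most $2\alpha s\sqrt z\le2\alpha s(b-\eta)$. Hence $\partial_\tau\Phi\le s\gamma\alpha^2/2$. By (12), $\Phi\le s\Phi+s\gamma\alpha^2$. Therefore,

$$\partial_qH=e^{2\tau}(\Phi+\partial_\tau\Phi)\le e^{2\tau}s\big(\Phi+\tfrac32\gamma\alpha^2\big).\tag{14}$$

Put $\theta=(\partial_qH)_+/H$ on $\{z>0\}$ and $\theta=0$ elsewhere. This is a weight, by (14) and because $H\ge h\alpha+e^\tau\Phi$ on $\{z\ge0\}$. Convexity, (13) and (14) now give (8).

Finally, if $m=\alpha^2$ and $b\ge4\alpha$, then $z\ge3b^2/16\ge3\alpha^2$. Thus $s\ge\frac9{10}$ and $\Phi\ge\frac45z\ge b^2/8$. $\square$

THEOREM 2.5 (Pointwise extinction). *Under the assumptions of Lemma* 2.4, *for every $t>0$,*

$$\sup_xE(u_t(x)\wedge1)\to0\qquad\text{as }\varepsilon\to0.$$

PROOF. Let $H$ and $q_1$ be as in Lemma 2.4. Choose a positive $C^1$ function $\ell$ on $[0,1)$ such that $\ell=1$ on $[0,q_1]$, $0\le-\ell'\le\ell/(256(1-q))$ and $\ell(q)\to0$ as $q\to1$. Put

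$$F(q,b)=-\ell(q)\big(\sqrt{b+4\alpha}-\sqrt{8\alpha}\big),\qquad\theta_F=\tfrac12\partial_b^2F=\frac{\ell(q)}{8(b+4\alpha)^{3/2}}.$$

If $q\le q_1$ or $b\le4\alpha$, then $\partial_qF\le0\le\theta_FH$. Otherwise, (11) gives

$$\theta_FH\ge\frac{\ell(q)\sqrt{b+4\alpha}}{256(1-q)}\ge\partial_qF.$$

Theorem 2.3 and the inequality $b\wedge1\le\sqrt b$ yield

$$E(u_t(x)\wedge1)\le\|u_0\|_\infty/A+\sqrt{8\alpha}+\ell(q_*)\sqrt{\|u_0\|_\infty+4\alpha}+o(1).$$

Let $\varepsilon\to0$, $q_*\to1$, $A\to\infty$ and $\alpha\to0$, in this order. $\square$

**3. Comparison results for Laplace functionals.** Let $Z^\varepsilon_{s,t}(dx,dy)$ be the fundamental solution of the linear equation, driven by an independent copy of the noise. We write $E^*$ for the corresponding expectation and put $\varphi Z^\varepsilon_{s,t}(dy)=\int\varphi(x)Z^\varepsilon_{s,t}(dx,dy)$. We use the following result of Tsai [18].

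*Under* (2), *$Z^\varepsilon$ converges in law in the space of continuous functions from $\{(s,t):s\le t\}$ to the Radon measures on $\mathbb R^2\times\mathbb R^2$ with the vague topology. The limit $Z$ is the critical stochastic heat flow, with a parameter determined by $\vartheta$ and $j$.*

We write $u^\varepsilon\Rightarrow U$ if, for all $t_1,\ldots,t_n>0$, the measures $u^\varepsilon_{t_i}(x)\,dx$ converge jointly in law to $(U_{t_i})_{i\le n}$ in the vague topology.

Fix $0<t_1<\cdots<t_n=T$, functions $\varphi_i\in C_c^+(\mathbb R^2)$ and $\kappa\ge0$. With $r_i=T-t_i$, define

$$Y_r^\varepsilon=\sum_{r_i\le r}\varphi_iZ^\varepsilon_{r_i,r},\qquad N_r^\varepsilon=\langle Y^\varepsilon_r,1\rangle-\sum_{r_i\le r}\langle\varphi_i,1\rangle,\qquad\mathcal E_r^\varepsilon=e^{-\kappa N^\varepsilon_r-\frac12\kappa^2\langle N^\varepsilon\rangle_r}.\tag{15}$$

The process $N^\varepsilon$ is a continuous martingale with

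$$d\langle N^\varepsilon\rangle_r=\beta\iint R_\varepsilon(x-y)Y^\varepsilon_r(x)Y^\varepsilon_r(y)\,dx\,dy\,dr.$$

It is bounded in $L^2$ by Lemma 2.1. It is also bounded below, so that $\mathcal E^\varepsilon\le C$. Our propagation operator is

$$\mathcal G^\varepsilon(t,z)=E^*\big(\mathcal E^\varepsilon_{T-t}\,e^{-\langle Y^\varepsilon_{T-t},z\rangle}\big),\qquad z\ge0.$$

Formally, it belongs to the linear equation with an added branching term, that is, to $\sigma^2(b)=b^2+2\kappa b$. It is Mytnik's duality for superprocesses in a random environment [16], with the quadratic drift of the dual process written as a Girsanov density.

LEMMA 3.1 (Comparison of Laplace functionals). *Let $z\ge0$ be a mild solution of $\partial_tz=\frac12\Delta z+\sqrt\beta\,a\,\xi^\varepsilon$, with $z_0$ deterministic, bounded and continuous. Assume that $z$ and $a$ are adapted, and are continuous and bounded in every $L^p$ on $[0,T]\times\mathbb R^2$. Put*

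$$d_t(x,y)=a_t(x)a_t(y)-z_t(x)z_t(y)-\kappa(z_t(x)+z_t(y)).$$

*Then, with $C$ independent of $\varepsilon$, $z$ and $a$,*

$$\Big|Ee^{-\sum_i\langle z_{t_i},\varphi_i\rangle}-\mathcal G^\varepsilon(0,z_0)\Big|\le C\int_0^T\!\!\int R_\varepsilon(y)\sup_xE|d_t(x,x+y)|\,dy\,dt.\tag{16}$$

PROOF. We fix $\varepsilon$ and omit it from the notation. Define

$$\Xi_t=\mathcal E_{T-t}\exp\Big(-\sum_{t_i<t}\langle z_{t_i},\varphi_i\rangle-\langle Y_{T-t},z_t\rangle\Big),\qquad J(t)=EE^*\Xi_t.$$

Then $J$ is continuous, and the left-hand side of (16) is $|J(T)-J(0)|$.

Let $[t,t+h]$ contain none of the $t_i$, and put $r=T-t-h$. Given $Y$, the process $\langle Y_r,P_{t+h-s}z_s\rangle$, $s\in[t,t+h]$, is a martingale. Given $z$, so is $\langle Y_v,P_{r+h-v}z_t\rangle$, $v\in[r,r+h]$. Both start at $\langle Y_r,P_hz_t\rangle$. Their terminal values are the pairings in $\Xi_{t+h}$ and $\Xi_t$, respectively.

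Apply Itô's formula to the negative exponential of the first martingale, and to the negative exponential of the second multiplied by $\mathcal E_v$. The first gives the term $a_t(x)a_t(y)$. The second gives $z_t(x)z_t(y)$ and, from the covariation with $N$, the term $\kappa(z_t(x)+z_t(y))$. Subtracting, dividing by $h$ and letting $h\to0$, we obtain

$$J'(t)=\frac\beta2\iint R_\varepsilon(x-y)\,EE^*\big(\Xi_tY_{T-t}(x)Y_{T-t}(y)d_t(x,y)\big)\,dx\,dy.\tag{17}$$

The passage to the limit is justified by $L^p$-continuity and the bound $\|Y_r(x)\|_p\le C_{\varepsilon,p}\sum_{r_i\le r}P_{r-r_i}\varphi_i(x)$. This bound follows from the Feynman–Kac formula for moments, since $R_\varepsilon$ is bounded.

In (17), we use $0\le\Xi_t\le C$ and the independence of $Y$ and $d$. By Lemma 2.1, $\beta E^*\int Y_r(x)Y_r(x+y)\,dx\le C$. This proves (16). $\square$

LEMMA 3.2 (Convergence of the propagation operator). *Let $Y$ and $N$ be defined by* (15) *with $Z$ in place of $Z^\varepsilon$. Then $N$ is a continuous square integrable martingale and*

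$$\mathcal G^\varepsilon(0,u_0)\to E^*\exp\big(-\langle Y_T,u_0\rangle-\kappa N_T-\tfrac12\kappa^2\langle N\rangle_T\big).$$

PROOF. Let $\psi(x)=\cosh x_1+\cosh x_2$. The process $e^{-r/2}\langle\varphi_iZ^\varepsilon_{r_i,r},\psi\rangle$ is a nonnegative martingale. Hence $\sup_{r\le T}\langle Y_r^\varepsilon,\psi\rangle$ is bounded in probability, uniformly in $\varepsilon$. Tsai's theorem therefore extends to bounded continuous test functions in the second variable, and

$$(\langle Y_T^\varepsilon,u_0\rangle,N^\varepsilon)\to(\langle Y_T,u_0\rangle,N)\qquad\text{in law in }\mathbb R\times C[0,T].$$

The $L^2$ bound shows that $N$ is a square integrable martingale.

Continuous martingales which converge in law converge jointly with their quadratic variations ([15], Corollary VI.6.29). Since $\langle N\rangle$ is a measurable function of $N$, this convergence is also joint with that of $\langle Y_T^\varepsilon,u_0\rangle$. The assertion follows because $\mathcal E^\varepsilon\le C$. $\square$

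For the linear equation and $\kappa=0$, the right-hand side of (16) vanishes. By Tsai's theorem and a truncation of $u_0$ using first moments, the limit in Lemma 3.2 is then the Laplace functional of $(u_0Z_{0,t_i})_{i\le n}$.

THEOREM 3.3 (Critical limit for nonnegative offset). *Assume that $\sigma>0$ on $(0,\infty)$ and that the limit* (3) *exists, with $0\le\kappa<\infty$. Then $u^\varepsilon\Rightarrow U^\kappa$, where the measure-valued process $U^\kappa$ is determined by*

$$E\exp\Big(-\sum_i\langle U^\kappa_{t_i},\varphi_i\rangle\Big)=E^*\exp\big(-\langle Y_T,u_0\rangle-\kappa N_T-\tfrac12\kappa^2\langle N\rangle_T\big).\tag{18}$$

*In particular, if $\kappa=0$, then the limit is the stochastic heat flow $(u_0Z_{0,t})_{t>0}$.*

PROOF. We apply Lemma 3.1 with $z=u$ and $a=\sigma(u)$. The function $\zeta(b)=\sigma(b)-b$ is bounded and Lipschitz, with $\zeta(0)=0$ and $\zeta(\infty)=\kappa$. Writing $b=u_t(x)$ and $b'=u_t(x+y)$, we have

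$$d_t(x,x+y)=b(\zeta(b')-\kappa)+b'(\zeta(b)-\kappa)+\zeta(b)\zeta(b').$$

For every $\alpha>0$, there is $C_\alpha$ such that $b|\zeta(b)-\kappa|+\zeta(b)^2\le\alpha b+C_\alpha(b\wedge1)$. Hence

$$|d_t(x,x+y)|\le C|b-b'|+\alpha(b+b')+C_\alpha(b\wedge1+b'\wedge1).$$

The first moments of $u$ are bounded. By part 3 of Lemma 2.1 and Theorem 2.5, the inner integral in (16) is therefore bounded and tends to zero for every $t>0$.

By Lemma 3.2, the Laplace functionals converge to the right-hand side of (18). The bound on the first moments gives tightness. The limiting finite-dimensional laws are consistent and define $U^\kappa$. $\square$

COROLLARY 3.5 (Nonlinearity of the limit). *Let $u_0\equiv\rho$, $t>0$ and $\varphi\in C_c^+(\mathbb R^2)$. Then $E\langle U_t^\kappa,\varphi\rangle=\rho\langle\varphi,1\rangle$ and*

$$\operatorname{Var}\langle U_t^\kappa,\varphi\rangle=(\rho^2+2\kappa\rho)\operatorname{Var}\langle1Z_{0,t},\varphi\rangle.$$

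PROOF. Take $n=1$ and replace $\varphi$ by $h\varphi$ in (18). With $X=\rho(\langle\varphi,1\rangle+N_t)$, the right-hand side is $E^*e^{-V}$, where

$$V=h(X+\kappa N_t)+\tfrac12h^2\kappa^2\langle N\rangle_t.$$

For $0<h\le1$, $V$ is bounded below, and so

$$|e^{-V}-1+V|\le C(V^2\wedge|V|)\le Ch^2\big((X+\kappa N_t)^2+\langle N\rangle_t\big).$$

By dominated convergence,

$$E^*e^{-V}=1-hE^*X+\tfrac12h^2\big(E^*(X+\kappa N_t)^2-\kappa^2E^*N_t^2\big)+o(h^2).$$

This gives the mean and the variance $(\rho^2+2\kappa\rho)E^*N_t^2$. The case $\kappa=0$, $\rho=1$ identifies $E^*N_t^2$. $\square$

The variance of the stochastic heat flow is positive for $\varphi\ne0$ (see [2, 5]). Thus different offsets give different limits. For $\kappa>0$, the variance is not proportional to $\rho^2$, so that $U^\kappa$ is not given by a linear flow, whatever its parameter.

EXAMPLE 3.6. The coefficients $b(1+10e^{-b})$ and $b(1-e^{-b})$ both lead to the stochastic heat flow, although their slopes at zero are $11$ and $0$. The coefficient $b+\kappa\tanh b$ leads to $U^\kappa$. Positivity of $\sigma$ cannot be omitted: if $\sigma(\rho)=0$, then $u\equiv\rho$ is a solution.

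**4. Limit results for negative offsets.** We now assume that

$$\limsup_{b\to\infty}(\sigma(b)-b)\le-c\qquad\text{for some }c\in(0,\infty).\tag{19}$$

We first consider a constant initial value $\rho$, so that $u$ is stationary in space. Put $w=u-c$ and

$$\Gamma(t,y)=E\sigma(u_t(0))\sigma(u_t(y)),\qquad g(t,y)=\Gamma(t,y)-Ew_t(0)w_t(y).$$

A hat denotes the Laplace transform in $t$ at $\mu=\lambda+1$. It is finite for these functions by Lemma 2.1. On functions on $E_\varepsilon$, define

$$\mathcal Kf(y)=\beta\int_0^\infty e^{-\mu r}\int p_{2r}(y-y')R_\varepsilon(y')f(y')\,dy'\,dr.$$

This operator preserves positivity and is symmetric with respect to $R_\varepsilon(y)\,dy$. The Itô isometry, (4) and (5) give

$$\widehat\Gamma-\mathcal K\widehat\Gamma=(\rho-c)^2/\mu+\widehat g,\qquad 1/L\le1-\mathcal K1\le C/L.\tag{20}$$

With $\delta=\varepsilon^{2(1-q_*)}$ as before, we put

$$M_t=P_\delta u_{t-\delta}(0),\qquad I(q_*)=\int_\delta^\infty e^{-\mu t}E(c-M_t)_+^2\,dt.$$

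LEMMA 4.1 (Bounds for the source term).

1. *For every $\alpha>0$, there is $q_*<1$ such that $\limsup_{\varepsilon\to0}(\sup_{E_\varepsilon}\widehat g+I(q_*))\le\alpha$.*
2. *If also $\sigma(b)\ge b-c$ for all $b$, then $\liminf_{\varepsilon\to0}(\inf_{E_\varepsilon}\widehat g+I(q_*))\ge0$ for every $q_*\in(0,1)$.*

PROOF. Let $\chi$ be Lipschitz with $\mathbb 1_{[0,A/2]}\le\chi\le\mathbb 1_{[0,A]}$. Put

$$\chi_{t,x}=\chi(P_{2\delta_1}u_{t-\delta_1}(x)),\qquad f(t)=E\chi_{t,0}\,\sigma^2(u_t(0)).$$

Then $E(1-\chi_{t,x})\le2\rho/A$, and $f$ is bounded by (7). For $t\ge2\delta_1$ and $y\in E_\varepsilon$, we split $g=g_1+g_2$ by inserting $\chi_{t,0}$ and $1-\chi_{t,0}$, respectively, into the expectations. By Lemma 2.2 and (6),

$$g_1(t,y)=f(t)-E\chi_{t,0}(M_t-c)^2-\int_0^\delta E(\chi_{t,0}S_v^{t,0})\,k(v)\,dv+o(1).$$

As in the proof of Theorem 2.3, we may replace $S_v^{t,0}$ by $\int_{|x|\le L\sqrt v}\sigma^2(u_{t-v}(x))\,\pi_v(dx)$.

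For such $x$ and fixed $t$, we have $E|\chi_{t,0}-\chi_{t-v,x}|=o(1)$. Indeed, by part 1 of Lemma 2.1, the martingale increment

$$P_{2\delta_1}u_{t-\delta_1}(0)-P_{2\delta_1+v}u_{t-\delta_1-v}(0)$$

has second moment at most $Ce^{\lambda t}\delta/\delta_1$, and the kernels $p_{2\delta_1+v}$ and $p_{2\delta_1}(\cdot-x)$ differ by at most $CL\sqrt{\delta/\delta_1}$ in $L^1$. The variable $u_{t-v}(x)$ is bounded in $L^p$ on both $B(t,0)$ and $B(t-v,x)$. Hölder's inequality and stationarity therefore give $E\chi_{t,0}S_v^{t,0}=f(t-v)+o(1)$.

All error terms are bounded uniformly in $t$. Integrating in $t$, we obtain, uniformly in $y\in E_\varepsilon$,

$$\int_{2\delta_1}^\infty e^{-\mu t}g_1(t,y)\,dt=\int_{2\delta_1}^\infty e^{-\mu t}\big((1-Q(\delta))f(t)-E\chi_{t,0}(M_t-c)^2\big)\,dt+o(1).\tag{21}$$

1. By (19), there is $C_\alpha\ge1$ such that $\sigma^2(b)\le(b-c)_+^2+\alpha b+C_\alpha$. With $\tau=-\log(1-q)$, put

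$$K=(b-c)_+^2+\alpha(1+b)+C_\alpha e^{-\nu\tau}\sqrt{1+b},$$

$$H=e^\tau K,\qquad\theta=e^\tau\big(1-\tfrac18e^{-\nu\tau}(1+b)^{-3/2}\big).$$

Then $H(0,\cdot)\ge\sigma^2$ and $\partial_b^2H\le2\theta$. The inequality $\partial_qH\ge\theta H$ is equivalent to $8\nu C_\alpha(1+b)^2\le K$, which holds for small $\nu>0$. Thus $H$ is an upper function.

For $q$ near $1$, we have $K\le(b-c)_+^2+2\alpha(1+b)$. Choose $q_*$ accordingly. By Theorem 2.3, the right-hand side of (21) is at most

$$-I(q_*)+C\alpha+C/A+o(1),$$

with $C$ independent of $\alpha$ and $A$.

The function $(\sigma(b)-b+c)_+$ is bounded and tends to zero at infinity. After enlarging $C_\alpha$, this gives

$$\sigma(b)\sigma(b')-(b-c)(b'-c)\le C|b-b'|+\alpha(b+b')+C_\alpha.$$

Hence $g_2\le2\alpha\rho+2C_\alpha\rho/A+o(1)$, by part 3 of Lemma 2.1. Also, $g$ is bounded above, so that the times $t<2\delta_1$ contribute at most $o(1)$. Let $\varepsilon\to0$ and then $A\to\infty$. This proves the assertion with $C\alpha$ in place of $\alpha$, which suffices.

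2. For $\eta>0$, direct differentiation shows that (8) holds with

$$H=\frac{(b-c)_+^2}{1-q}-\frac{\eta^2}{(1-q)^2},\qquad\theta=\frac{1\wedge((b-c)_+/\eta)}{1-q}.$$

By Theorem 2.3, the right-hand side of (21) is at least

$$-I(q_*)-\frac{C\eta^2}{1-q_*}-o(1).$$

Since $\sigma(b)-b+c$ is now nonnegative and bounded, $\sigma(b)\sigma(b')-(b-c)(b'-c)$ is bounded below. Thus $g\ge-C$ and $g_2\ge-C/A$. Let $\varepsilon\to0$, $A\to\infty$ and $\eta\to0$. $\square$

THEOREM 4.2 (Deterministic limit at low density). *Assume* (19) *and $u_0\le c$. Then, for all $t>0$ and $\varphi\in C_c(\mathbb R^2)$,*

$$\langle u^\varepsilon_t,\varphi\rangle\to\langle P_tu_0,\varphi\rangle\qquad\text{in }L^2.$$

PROOF. Let $\bar u$ be the solution with initial value $c$ and the same noise. For this solution, (20) gives

$$0\le\sup_{E_\varepsilon}\widehat\Gamma\le L\sup_{E_\varepsilon}\widehat g.\tag{22}$$

By part 1 of Lemma 4.1, the right-hand side is $o(L)$. The Laplace transform of $E(\bar u_t(0)-c)^2$ is $\mathcal K\widehat\Gamma(0)\le\sup\widehat\Gamma$. Hence

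$$\int_0^\infty e^{-\mu t}E\bar u_t(0)^2\,dt=o(L).\tag{23}$$

Since $\sigma(u)\le Cu\le C\bar u$, the Itô isometry yields

$$\operatorname{Var}\langle u_t,\varphi\rangle\le C\beta\|\varphi\|_2^2\int_0^tE\bar u_s(0)^2\,ds\to0.\qquad\square$$

If $\mathrm{Lip}(\sigma)\le1$, then $b-\sigma(b)$ is nondecreasing, so that the offset always exists in $[-\infty,0]$.

THEOREM 4.3 (Critical limit for 1-Lipschitz coefficients). *Assume that $\mathrm{Lip}(\sigma)\le1$ and $u_0\equiv\rho$. Let $c=\lim_{b\to\infty}(b-\sigma(b))\in[0,\infty]$. Then*

$$u^\varepsilon\Rightarrow\big((\rho\wedge c)\,dx+(\rho-c)_+\,1Z_{0,t}\big)_{t>0}.$$

PROOF. If $c=0$, the equation is linear. If $\rho\le c$, the result follows from Theorem 4.2, applied with a finite constant in (19). Let $0<c<\rho$, and let $\bar u$ be as in the previous proof.

By (22) and part 1 of Lemma 4.1, for each $\alpha>0$ there is $q_*$ such that $\limsup_{\varepsilon\to0}I(q_*)\le\alpha$ for $\bar u$. The same bound holds for $u$, because $u\ge\bar u$. Since $\sigma(b)\ge b-c$, part 2 of the lemma shows that the source term of $u$ satisfies

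$$\liminf_{\varepsilon\to0}\ \inf_{E_\varepsilon}\widehat g\ge0.\tag{24}$$

The difference $z=u-\bar u\ge0$ has initial value $\rho-c$ and noise coefficient $a=\sigma(u)-\sigma(\bar u)$. As $|a|\le z$, its local characteristics are dominated by those of the linear equation. Thus

$$d(t,y):=E|z_t(0)z_t(y)-a_t(0)a_t(y)|=Ez_t(0)z_t(y)-\Gamma_z(t,y),$$

where $\Gamma_z(t,y)=Ea_t(0)a_t(y)$. As in (20),

$$\widehat\Gamma_z-\mathcal K\widehat\Gamma_z=(\rho-c)^2/\mu-\widehat d.$$

Put $D=\widehat\Gamma-\widehat\Gamma_z$. By the Cauchy–Schwarz inequality, (23) and Lemma 2.1,

$$\sup|D|\le2\int_0^\infty e^{-\mu t}\|\bar u_t(0)\|_2\|u_t(0)\|_2\,dt=o(L).$$

We integrate the identity $D-\mathcal KD=\widehat g+\widehat d$ against $R_\varepsilon$. The symmetry of $\mathcal K$ and (20) give

$$\int(\widehat g+\widehat d)\,R_\varepsilon\,dy=\int D\,(1-\mathcal K1)\,R_\varepsilon\,dy=o(1).$$

Together with (24) and $d\ge0$, this implies $\int\widehat d\,R_\varepsilon\,dy\to0$. Lemmas 3.1 and 3.2 with $\kappa=0$ now show that $z\Rightarrow((\rho-c)1Z_{0,t})_{t>0}$. Finally, $\bar u_t(x)\,dx\to c\,dx$ in probability by Theorem 4.2. $\square$

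For example, $\sigma(b)=\sqrt{1+b^2}-1$ has a deterministic limit for $\rho\le1$ and the limit $dx+(\rho-1)1Z_{0,t}$ for $\rho>1$.

REMARK 4.4. We do not treat $\kappa=+\infty$. For $\kappa<0$ and initial values which exceed $|\kappa|$, we identify the limit only in the setting of Theorem 4.3. All convergence statements concern finite-dimensional distributions.

## APPENDIX

PROOF OF LEMMA 2.1. 1. Put $w=u+C_0$, so that $0\le\sigma(u)\le w$, and let $m(t)=\sup_xEw_t(x)^2$. The Itô isometry gives

$$m(t)\le m(0)+\int_0^tk(t-s)m(s)\,ds.$$

The function $m(t)=E\int Y_t(x)^2dx$ satisfies the same inequality, by (4). In both cases $m$ is locally bounded, and (5) implies $e^{-\lambda t}m(t)\le Lm(0)$.

2. The solution restarted at time $s$ from $u_s\wedge n$ converges to $u$ in $L^2$ as $n\to\infty$. By conditioning and Fatou's lemma, it suffices to take $s=0$ and to find $p$ and $C$ independent of the bounded initial value. Put

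$$h_t=P_tw_0\ge1,\qquad m(t)=\sup_{r\le t,\ x}\frac{\|w_r(x)\|_p^2}{h_r(x)^2}<\infty.$$

As in [12], we use a martingale inequality whose constant tends to one as $p\downarrow2$. By Burkholder [3], a continuous martingale $X$ satisfies $\|X_t\|_p\le(p-1)\|(X_0^2+\langle X\rangle_t)^{1/2}\|_p$ for $p\ge2$. With Minkowski's inequality, this gives

$$\|w_t(x)\|_p^2\le(p-1)^2\Big(h_t(x)^2+\int_0^tm(s)\,V_s\,ds\Big),$$

where

$$V_s=\beta\iint p_{t-s}(x-y)\,p_{t-s}(x-y')\,R_\varepsilon(y-y')\,h_s(y)\,h_s(y')\,dy\,dy'.$$

The product $p_{t-s}(x-y)p_s(y-z)$ equals $p_t(x-z)$ times a Gaussian density in $y$ with variance $s(t-s)/t$. Hence, by (4),

$$V_s\le h_t(x)^2\,\bar k\big(s(t-s)/t\big)\le h_t(x)^2\big(\bar k(s)+\bar k(t-s)\big).$$

For $t\le\varepsilon^{2(1-q)}$ and small $\varepsilon$, we have $\int_0^t\bar k\le(1+q)/2$. Therefore,

$$m(t)\le(p-1)^2\Big(1+\frac{1+q}2\,m(t)+\int_0^t\bar k(s)m(s)\,ds\Big).$$

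Choose $p>2$ with $(p-1)^2(1+q)/2<1$ and apply Gronwall's lemma.

3. Let $r=\varepsilon^2\sqrt L$ and $M=P_ru_{t-r}(x)$. Part 2 and $R_\varepsilon\le C\varepsilon^{-2}$ give

$$E((u_t(x)-M)^2\mid\mathcal F_{t-r})\le C\beta\varepsilon^{-2}r(1+M)^2.$$

Thus $E|u_t(x)-M|\le CL^{-1/4}$. The same holds at $x+y$. The assertion follows since $\|p_r-p_r(\cdot+y)\|_{L^1}\le C\varepsilon/\sqrt r=CL^{-1/4}$ and $Eu\le\|u_0\|_\infty$. $\square$

PROOF OF LEMMA 2.2. For small $\varepsilon$, the quantity $L^4\delta/\delta_1$ is small, so that (7) applies at all times which occur. By (6), (7) and the Gaussian bound on $\pi_v$,

$$\|P_au_s(x)-P_{a+v}u_{s-v}(x)\|_{B,2}^2\le C\int_a^{a+v}k(v')\,dv'\le C\beta\log(1+L^4)=o(1),$$

where we used $a+\varepsilon^2\ge r$. The same estimate holds for $(a',x')$.

It remains to compare the two averages at time $s-v$, with $v=L^4r$. The kernels $p_{a+v}(x-\cdot)$ and $p_{a'+v}(x'-\cdot)$ differ by at most $C/L$ in $L^1$. Their integrals against $\exp(|\cdot-x_0|^2/\delta_1)$ are bounded. By (7) and the inequalities of Minkowski and Cauchy–Schwarz,

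$$\|P_{a+v}u_{s-v}(x)-P_{a'+v}u_{s-v}(x')\|_{B,2}\le CL^{-1/2}.\qquad\square$$
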